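\documentclass{amsart}
\usepackage{amsthm,amssymb}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Hbar}{\overline{\mathcal H}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{block}[thm]{}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\title[Hyperbolicity of Hurwitz spaces]{Hyperbolicity of Hurwitz spaces\\ of coverings of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth, projective, complex curve of genus $g\geq 2$. Consider the compactified Hurwitz space of degree $d$ coverings of $Y$ with $n$ unordered simple branch points and monodromy group $S_d$. We prove that it is of general type and satisfies the Green--Griffiths--Lang conjecture as soon as $d$ exceeds a bound which depends only on the ratio $n/g$: one proper subvariety contains all its rational, elliptic and entire curves. Under a stronger bound on $d$ it is Kobayashi hyperbolic modulo a proper subvariety, and every subvariety not contained in the latter is of general type. The same holds for the coverings whose Tschirnhausen module has a fixed general determinant.
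\end{abstract}

\maketitle

\section*{Introduction}
Let $Y$ be a smooth, irreducible, projective curve of genus $g$. We denote by $\mathcal H^0_{d,n}(Y)$ the Hurwitz space of degree $d$ coverings $\pi:X\to Y$ with $n=2e$ unordered simple branch points and monodromy group $S_d$. For $Y=\mathbb P^1$ and $d\leq 5$ it is unirational \cite{AC}. For $g\geq 1$ the line bundle $\det(\pi_*\mathcal O_X/\mathcal O_Y)^{-1}$ defines a morphism to $Pic^eY$, with fibers $\mathcal H^0_{d,A}(Y)$. Kanev proved in \cite{K} that these fibers are unirational for $d=3,4,5$ once $n$ exceeds a linear function of $g$; the inequality $n\geq 80g$ suffices. His proof rests on structure theorems particular to these degrees, and it leaves open what happens in higher degree. For results on the Kodaira dimension when $Y=\mathbb P^1$ we refer to \cite{FaM}.

We show that in large degree the situation is the opposite one, in a strong sense. Green, Griffiths and Lang conjectured that on a projective variety of general type a single proper subvariety contains all entire curves, hence all rational and elliptic curves \cite{GG}, \cite{La}. Lang predicted moreover that the variety is Kobayashi hyperbolic modulo such a subvariety, and that the subvarieties not contained in it are of general type. We establish these properties for Hurwitz spaces.

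Let $\Hbar=\Hbar{}^0_{d,n}(Y)$ be the normalization of the symmetric power $Y^{(n)}$ in $\mathcal H^0_{d,n}(Y)$. If $B$ is a smooth, projective curve and $\gamma:B\to\Hbar$ is a morphism, we denote by $\deg\gamma$ the degree of the pull-back of the ample divisor $\{D\in Y^{(n)}\mid D\geq y_0\}$.

\begin{thm}\label{t1}
There is an absolute constant $c$ with the following property. Let $Y$ have genus $g\geq 2$, let $R\geq 2$ be a real number, let $n$ be even, and suppose
\[
4\leq n\leq Rg,\qquad d\geq R^{cR}.
\]
Then $\Hbar$ is of general type, and there is a Zariski closed subset $Z\subsetneq\Hbar$ such that:
\begin{enumerate}
\item every nonconstant holomorphic map $\mathbb C\to\Hbar$ has its image in $Z$;
\item every nonconstant morphism $\gamma:B\to\Hbar$ from a smooth, irreducible, projective curve, whose image is not contained in $Z$, satisfies
\[
2g(B)-2\ \geq\ \frac{g-1}{n}\,\deg\gamma .
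\]
\end{enumerate}
\end{thm}

\begin{thm}\label{t2}
There is an absolute constant $c$ with the following property. Let $g\geq2$, let $n\geq 4$ be even and let $d\geq n^{cn^2}$. Then there is a Zariski closed subset $Z\subsetneq\Hbar$ such that:
\begin{enumerate}
\item the Kobayashi pseudodistance of $\Hbar$ is positive between any two distinct points which do not both belong to $Z$;
\item every irreducible subvariety of $\Hbar$ not contained in $Z$ is of general type.
\end{enumerate}
\end{thm}

\begin{cor}\label{c3}
Let $n>g$ and let $A\in Pic^eY$ be general. Under the hypothesis of either theorem, its conclusions hold for every irreducible component of the closure of $\mathcal H^0_{d,A}(Y)$ in $\Hbar$.
\end{cor}

The curve $Y$ is arbitrary, and the bound on $d$ in Theorem~\ref{t1} does not grow with the dimension. Take for instance $n=80g$ and $A$ general. The closure of $\mathcal H^0_{d,A}(Y)$ is then a finite cover of $\mathbb P^{79g}$. It is unirational for $d\leq5$. Beyond an absolute bound on $d$ its rational curves are not even Zariski dense. Our method does not reach the case $g\leq 1$, nor the case where $Y$ and $d$ are fixed and $n$ tends to infinity, and it does not identify $Z$.

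The closest earlier results of this kind concern moduli spaces with high level structures \cite{Na}, \cite{Br}. There hyperbolicity comes from high ramification along the whole boundary. This mechanism is absent here, since $\Hbar\to Y^{(n)}$ has ramification index $1$, $2$ or $3$ along every divisor, whatever $d$ is.

We argue as follows. A curve $B\to\Hbar$ has a branch curve in $B\times Y$. Since $g\geq2$, the Riemann--Hurwitz formula forces the branch curve to be tangent to many fibers over $B$ when $B$ is rational or elliptic. We construct one section of an ample line bundle on $\Hbar$ whose order of vanishing along every arc bounds the tangencies of that arc, and this shows that there are too few of them. At a simple tangency two branch points with the same transposition collide. We obtain a section of high order along the corresponding divisor by a dimension count in the manner of Tai \cite{Ta}. One restriction to the divisor does not give a bound uniform in $g$, and we adapt the device of repeated restriction which Bakker and Grushevsky used for $\overline{\mathcal M}_g$ in \cite{BG}. More complicated tangencies are split into simple ones by a deformation, provided the limit covering has no automorphisms. The remaining limits are so rare that a second dimension count disposes of them. Twisting a negatively curved metric by a section is the method applied to symmetric powers in \cite{CCR}; see also \cite{GP}.

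Section~\ref{s1} fixes the varieties involved and counts coverings. Sections~\ref{s2} and~\ref{s3} contain the two dimension counts. In Section~\ref{s4} we combine them in Proposition~\ref{main} and deduce the theorems. Appendix~A gives an estimate of intersection numbers needed in Section~\ref{s3}.

\begin{notation}
We work over $\mathbb C$. From now on $g\geq 2$, and $d$ is larger than a suitable absolute constant. The canonical bundle of $Y$ is $K$. If $M$ is a line bundle on $Y$, then $M^{\boxtimes N}$ also denotes the pull-back of this bundle to any variety over $Y^N$. The bundle $K^{\boxtimes n}$ descends to an ample line bundle on $Y^{(n)}$, whose pull-back to $\Hbar$ is denoted by $\mathcal K$. Thus $\deg\gamma^*\mathcal K=(2g-2)\deg\gamma$. Throughout, $n$ is even, $4\leq n\leq Rg$ with $R\geq2$, $\theta$ is a positive integer, and
\[
\Lambda=\theta R .
\]
The letter $c_0$ stands for a sufficiently large absolute constant.
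\end{notation}

\section{Preliminaries}\label{s1}

\begin{block}\label{b1}
Let $N\geq2$ be even. The space $\mathcal H^0_{d,N}(Y)$ is a finite \'etale cover of the set of reduced divisors in $Y^{(N)}$. We denote its degree by $\nu_N$. A fiber consists of the conjugacy classes of tuples
\begin{equation}\label{tuple}
(\alpha_1,\beta_1,\dots,\alpha_g,\beta_g,\tau_1,\dots,\tau_N),\qquad
\prod_i[\alpha_i,\beta_i]\prod_a\tau_a=1,
\end{equation}
which generate $S_d$, where the $\tau_a$ are transpositions. The corresponding coverings have no automorphisms, so they form a universal family. They are the simple coverings which do not factor through a nontrivial \'etale covering of $Y$ \cite{BE}. By a theorem of Gabai and Kazez, the space of these coverings is connected for every $N>0$ (\cite{GK}, see \cite{Bu} Theorem~1.3).

Let $W_N^\circ$ be the space obtained by ordering the branch points $x_1,\dots,x_N$. It is connected as well. Indeed, let $\alpha,\beta$ generate $S_d$. The tuple $(\alpha,\beta,\beta,\alpha,1,\dots,1,\tau,\dots,\tau)$ is fixed by all braids supported in a disc containing the branch points, and these braids induce all permutations of the $x_a$. Let $W_N$ be the normalization of $Y^N$ in $W_N^\circ$. It is an irreducible projective variety, finite of degree $\nu_N$ over $Y^N$, and $\Hbar=W_n/S_n$.
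\end{block}

The proof of the next lemma uses the near equidistribution of commutators, as in \cite{GS}.

\begin{lem}\label{count}
One has
\[
(d!)^{2g-2}\binom d2^{N}\ \leq\ \nu_N\ \leq\ 3\,(d!)^{2g-2}\binom d2^{N}.
\]
For at most $d^{-g/3}\nu_N$ of the classes \eqref{tuple} the group generated by all $\alpha_i,\beta_i$ does not contain $A_d$.
\end{lem}

\begin{proof}
Norms and convolutions are taken with respect to the uniform probability measure on $S_d$. Let $d!\,\varphi(z)$ be the number of pairs $(\alpha,\beta)$ with commutator $z$. Let $d!\,\varphi_0(z)$ be the number of those which generate a group not containing $A_d$. The equation $\prod[\alpha_i,\beta_i]=z$ has $(d!)^{2g-1}\varphi^{*g}(z)$ solutions. At most $(d!)^{2g-1}\varphi_0^{*g}(z)$ of them generate a group not containing $A_d$.

By the formula of Frobenius $\varphi^{*g}=\sum_\chi\chi/\chi(1)^{2g-1}$. One has $\sum_{\chi(1)>1}\chi(1)^{-2}=O(d^{-2})$ by \cite{LS}. Hence $\varphi^{*g}(z)=2+O(d^{-2})$ for even $z$, uniformly in $g\geq2$, and $\|\varphi-1-\mathrm{sgn}\|_2=O(d^{-1})$. By \cite{Ba} one has $\|\varphi_0\|_1=O(d^{-1})$. Since $0\leq\varphi_0\leq\varphi$,
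\[
\|\varphi_0\|_2^2\leq\langle\varphi_0,\varphi\rangle\leq 2\|\varphi_0\|_1+O(d^{-1})\|\varphi_0\|_2 .
\]
So $\|\varphi_0\|_2=O(d^{-1/2})$ and $\varphi_0^{*g}\leq\|\varphi_0\|_2^2\|\varphi_0\|_1^{g-2}\leq d^{-g/3}$. It remains to sum over the $\binom d2^N$ choices of the $\tau_a$, and to note that conjugation acts freely on generating tuples.
\end{proof}

\begin{block}\label{b2}
Let $w\in W_N$ lie over $(x_1,\dots,x_N)$. Choose small disjoint discs around the distinct points among the $x_a$. Since $W_N$ is normal, the coverings parameterized by the points of $W_N^\circ$ near $w$ have the same restriction to the complement of the discs. Let $G(w)$ be the monodromy group of this restriction. We call $w$ \emph{degenerate} if $G(w)$ does not contain $A_d$. We use the same terms for points of $\Hbar$.

Suppose the only coincidences among the $x_a$ are $q$ disjoint pairs, and suppose that in each of the $q$ discs the two transpositions are equal. We then say that $w$ has \emph{$q$ equal pairs}. The local monodromy of $W_N\to Y^N$ is generated by the Dehn twists around these discs, and they fix the covering. So $W_N\to Y^N$ is \'etale at $w$.

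Let $T\subset W_N$ be the closure of the set of points with one equal pair. Let $T'\subset T$ be the closure of the set of those which are not degenerate. Both are unions of prime divisors. At a point $w$ with $q$ equal pairs the $q$ diagonals through $w$ are branches of $T$. If $w$ is not degenerate they are branches of $T'$.
\end{block}

\begin{dfn}\label{d1}
An \emph{arc} is a holomorphic map $\gamma$ from a disc with coordinate $t$ to $\Hbar$ which sends the punctured disc to $\mathcal H^0_{d,n}(Y)$. The branch points trace a curve $D$ in the product of the disc and $Y$. A branch $P$ of $D$ over $t=0$ has a parameterization
\[
t=u^{e_P},\qquad y=y_P(u),\qquad \ord_0y_P=f_P\in\{1,2,\dots,\infty\},
\]
where $y$ is a local coordinate on $Y$. The \emph{excess} of $\gamma$ is
\[
\ex(\gamma)=\sum_P\max(e_P-f_P,\,0).
\]
Since $\sum e_P=n$, one has $\ex(\gamma)<n$.
\end{dfn}

\section{Collisions of branch points with equal monodromy}\label{s2}

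\begin{block}\label{b3}
Let $\Gamma_N(M,j)$ be the space of sections of $M^{\boxtimes N}$ on $W_N$ which vanish to order at least $j$ along every component of $T'$. Put
\[
r_N=\inf\{\deg M/j \mid j\geq1,\ \Gamma_N(M,j)\neq0\}.
\]
On a resolution of $W_N$ let $H$ be the class of $\mathcal O_Y(y_0)^{\boxtimes N}$ and let $\tilde T$ be the strict transform of $T'$. For $x>0$ and $u\geq0$ put
\[
V_N(x,u)=\frac{\vol(xH-u\tilde T)}{N!\,\nu_N}.
\]
This function is continuous, nondecreasing in $x$ and nonincreasing in $u$ (\cite{Laz} \S2.2). For rational $x,u$ and divisible $m\to\infty$ one has
\[
\dim\Gamma_N(\mathcal O_Y(mxy_0),mu)=\nu_NV_N(x,u)\,m^N+o(m^N).
\]
In particular $V_N(x,0)=x^N$, and $V_N(x,1)=0$ if $x<r_N$.

Let $N\geq4$. The nondegenerate points with the single equal pair $x_1=x_2$ form a variety $U$. A point of $U$ consists of a covering in $W^\circ_{N-2}$, a point $y\in Y$ which is not a branch point, and an unordered pair of distinct points over $y$. So $U$ is irreducible, and $T'$ has $\binom N2$ components, the translates of the closure of $U$. Let $\overline U$ be the normalization of $W_{N-2}\times Y$ in $U$. For general $y_0\in Y$ its fiber over $y=y_0$ is a normal, possibly disconnected, variety $U_0$. The projection $p:U_0\to W_{N-2}$ is finite of degree $\binom d2$, and it is \'etale at the general points of $p^{-1}(T')$.
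\end{block}

\begin{lem}\label{lead}
Let $N\geq4$ and $s\in\Gamma_N(M,j)$. The restriction $s_0$ of $s/(x_1-x_2)^j$ to $U$ extends to a section on $\overline U$ of
\[
\Bigl(M^{\boxtimes(N-2)}\boxtimes(M^2\otimes K^j)\Bigr)\Bigl(j\sum_{a\geq3}\{x_a=y\}\Bigr).
\]
It vanishes to order at least $j$ along the preimage of $T'\subset W_{N-2}$.
\end{lem}

\begin{proof}
The factor $K^j$ is the $j$-th power of the conormal bundle of the diagonal. Fix Hermitian metrics on $Y$ and $M$. Take a point of $U$, and a coordinate disc around $y$ which contains no $x_a$, $a\geq 3$, and has radius comparable to $\delta=\min_{a\geq3}\mathrm{dist}(x_a,y)$. Keep $x_1=y$ and let $x_2$ vary in this disc. The disc so obtained in $Y^N$ lifts to $W_N$. Since $\|s\|$ is bounded on $W_N$, Cauchy's inequality gives $\|s_0\|=O(\delta^{-j})$, uniformly on $U$. So $s_0$ is bounded as a section of the displayed bundle, and it extends to the normal variety $\overline U$.

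A general point of a component of the preimage of $T'$ corresponds to a nondegenerate point of $W_N$ with two equal pairs, say $x_1=x_2$ and $x_3=x_4$. By \S\ref{b2} the section $s$ is divisible there by $(x_1-x_2)^j(x_3-x_4)^j$.
\end{proof}

\begin{lem}\label{descent}
If $N\geq4$, then $r_{N-2}\leq r_N+1$.
\end{lem}

\begin{proof}
Let $0\neq s\in\Gamma_N(M,j)$. Increasing $j$ and renumbering the branch points, we may assume that $s$ has order exactly $j$ along $U$. Then $s_0\neq0$. For general $y_0$ it vanishes on no component of $U_0$. By Lemma~\ref{lead} the norm of $s_0|_{U_0}$ is a nonzero element of $\Gamma_{N-2}\bigl(M(jy_0)^{\otimes\binom d2},\binom d2 j\bigr)$.
\end{proof}

\begin{lem}\label{volume}
Let $N\geq4$, let $x>0$ be rational and let $0\leq u\leq 1$. Then
\[
V_N(x,u)-V_N(x,1)\ \leq\ \frac{3\binom N2(2x+2g+N)}{\binom d2}\int_u^1V_{N-2}(x+1,v)\,dv .
\]
\end{lem}

\begin{proof}
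On the big cone of a smooth projective $N$-fold the volume is continuously differentiable. Its derivative in the direction of a prime divisor is $N$ times the restricted volume along that divisor (\cite{BFJ} Theorem~A and Corollary~C). So it suffices to bound, for rational $0<v<1$, the restricted volume of $xH-v\tilde T$ along one component of $\tilde T$.

Let $M=\mathcal O_Y(mxy_0)$ and $j=mv$. We have to bound the dimension of the space $\{s_0\mid s\in\Gamma_N(M,j)\}$. Filter it by the order of vanishing along the fiber $U_0$. Restricting to a general fiber of $\overline U\to W_{N-2}$, we see that a nonzero $s_0$ has order at most
\[
2mx+j(2g-2)+j(N-2)<m(2x+2g+N).
\]
Each graded piece embeds in the space of sections of $M(jy_0)^{\boxtimes(N-2)}$ on $U_0$ which vanish to order $j$ along $p^{-1}(T')$. The torsion-free sheaf $p_*\mathcal O_{U_0}$ embeds in a sum of $\binom d2$ copies of $\mathcal O_Y(ay_0)^{\boxtimes(N-2)}$, where $a$ is independent of $m$. So a graded piece has dimension at most
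\[
\binom d2\dim\Gamma_{N-2}\bigl(M((j+a)y_0),j\bigr)\leq\binom d2\nu_{N-2}V_{N-2}(x+1,v)\,m^{N-2}+o(m^{N-2}).
\]
Therefore the restricted volume is at most
\[
(N-1)!\,(2x+2g+N)\binom d2\nu_{N-2}V_{N-2}(x+1,v).
\]
Multiply by $N\binom N2/(N!\,\nu_N)$ and integrate, using the inequality $\nu_{N-2}/\nu_N\leq3\binom d2^{-2}$ of Lemma~\ref{count}.
\end{proof}

\begin{pro}\label{first}
Let $d\geq\Lambda^{c_0\Lambda}$. Then $\Gamma_n(K^m,4\theta m)\neq0$ for some $m\geq1$.
\end{pro}

\begin{proof}
Put $x=(g-1)/(4\theta)$. It suffices to prove that $r_n<2x$. Indeed, let $0\neq s\in\Gamma_n(M,j)$ with $\deg M<2xj$. Then $K^{j}\otimes M^{-4\theta}$ has positive degree, so its $l$-th power has a nonzero section $s'$ for some $l\geq 1$. The product $s^{4\theta l}\cdot (s')^{\boxtimes n}$ is as required, with $m=jl$.

Suppose $r_n\geq2x$. Let $k=\lceil x\rceil$, and for $0\leq i\leq k$ put
\[
N_i=n+2(k-1-i),\qquad \phi_i(u)=V_{N_i}(x+i,u).
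\]
Let $i\leq k-1$. Lemma~\ref{descent} gives $r_{N_i}\geq2x-(k-1-i)>x+i$, so $\phi_i(1)=0$. Since $i<x\leq g/4$, one has $N_i\leq n+g$ and $2(x+i)+2g+N_i\leq4(n+g)$. Thus Lemma~\ref{volume} yields
\[
\phi_i(u)\leq C\int_u^1\phi_{i+1}(v)\,dv,\qquad C=\frac{18(n+g)^3}{d^2}.
\]
One has $\phi_k\leq(x+k)^{n-2}$. Applying the last inequality $k$ times we obtain
\[
x^{n-2+2k}=\phi_0(0)\leq\frac{C^k}{k!}\,(x+k)^{n-2}.
\]
Now $k!\geq(x/3)^k$ and $(1+k/x)^{n-2}\leq\exp(kn/x)$. Hence
\[
1\leq\frac{3C}{x^3}\exp(n/x).
\]
Since $x\geq g/(8\theta)$, the right-hand side is at most $54(12\Lambda)^3\exp(8\Lambda)/d^2$. This is less than $1$, a contradiction.
\end{proof}

\section{Degenerate limits of coverings}\label{s3}

A point $w\in W_n$ defines a partition $Q(w)$ of $\{1,\dots,n\}$, whose blocks consist of the indices of coinciding branch points. For a block $J$ consider the function $\delta_J=\max_{a,b\in J}\mathrm{dist}(x_a,x_b)$ on $W_n$.

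\begin{pro}\label{second}
Let $d\geq\Lambda^{c_0\Lambda}$ and $\lambda=2\theta n$. For every large $m$ there is a nonzero section $s$ of $(K^m)^{\boxtimes n}$ on $W_n$ such that near every degenerate point $w$
\begin{equation}\label{small}
\|s\|=O\Bigl(\max_{J\in Q(w)}\delta_J^{\,|J|\lambda m}\Bigr).
\end{equation}
\end{pro}

\begin{proof}
Let $Y[n]\to Y^n$ be the Fulton--MacPherson space \cite{FuM}, that is, the fiber of $\overline{\mathcal M}_{g,n}\to\overline{\mathcal M}_g$ over $Y$. It is smooth, and its boundary divisors $D_J$, $|J|\geq2$, have simple normal crossings. Let $\pi:\widehat W\to Y[n]$ be the normalization of $Y[n]$ in $W_n^\circ$. The variety $\widehat W$ has quotient singularities, so $\pi$ is finite and flat. The bundle $(K^m)^{\boxtimes n}$ has the same sections on $\widehat W$ as on $W_n$. They form a space of dimension
\begin{equation}\label{all}
\nu_n(2g-2)^nm^n+O(m^{n-1}).
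\end{equation}

Fix a partition $Q$ with $r<n$ blocks, and let $Q'$ be the set of blocks with at least two elements. One has
\[
D_Q:=\bigcap_{J\in Q'}D_J\ \cong\ Y[r]\times\prod_{J\in Q'}\overline M_{0,|J|+1}.
\]
The restriction of $-D_J$ to $D_Q$ is $\psi_J+\psi'_J$, where $\psi_J$ and $\psi'_J$ are the cotangent classes at the node on $Y[r]$ and on $\overline M_{0,|J|+1}$. These classes are nef (see \cite{ACG}).

A configuration close to a point of $D_Q$ determines, up to isotopy, disjoint discs enclosing the blocks of $Q$. Consider the monodromy group of a covering over the complement of these discs. Its conjugacy class is locally constant. Since $\widehat W$ is normal, it defines a locally constant function on $\pi^{-1}(D_Q)$. Let $\Sigma_Q\subset\pi^{-1}(D_Q)$ be the open and closed subset where this group does not contain $A_d$. Let $\mathcal B_Q$ be the corresponding direct summand of the vector bundle $(\pi_*\mathcal O_{\widehat W})|_{D_Q}$. Its rank is the number of sheets of $\pi$ which tend to $\Sigma_Q$. The loops defining the $\alpha_i,\beta_i$ may be chosen outside the discs, so Lemma~\ref{count} gives
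\begin{equation}\label{rank}
\rk\mathcal B_Q\leq d^{-g/3}\nu_n .
\end{equation}

Let $\mathcal I_Q$ be the sum of the ideal sheaves $\mathcal O(-\sum_{J\in Q'}j_JD_J)$ with $j_J\geq 0$ and $\sum j_J/|J|\geq\lambda m$. We require that, for every $Q$, the section $s$ belongs to $\mathcal I_Q\mathcal O_{\widehat W}$ at all points of $\Sigma_Q$. This implies \eqref{small}. Indeed, if $w$ is degenerate, then its preimage in $\widehat W$ is a compact subset of $\Sigma_{Q(w)}$. Near this subset $\delta_J$ is comparable to the absolute value of a local equation of $D_J$.

Let us count these linear conditions for one $Q$. By flatness, the summand of $\pi_*(\mathcal O_{\widehat W}/\mathcal I_Q\mathcal O_{\widehat W})$ which corresponds to $\Sigma_Q$ has a filtration with quotients $\mathcal B_Q(-\sum j_JD_J)$, where $\sum j_J/|J|<\lambda m$. So the number of conditions is at most $\sum_j h^0(D_Q,\mathcal B_Q\otimes L_j)$, where $L_j$ is a nef line bundle of class
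\[
m(2g-2)\sum_{J\in Q}|J|\,F_J+\sum_{J\in Q'}j_J(\psi_J+\psi'_J).
\]
Here $F_J$ is the class of a fiber of the $J$-th projection $Y[r]\to Y$. By Fujita's vanishing theorem (\cite{Laz} Theorem~1.4.35) there is a very ample $L$ on $D_Q$, independent of $m$ and $j$, such that $h^0(\mathcal B_Q\otimes L_j)\leq\chi(\mathcal B_Q\otimes L_j\otimes L)$. Apply the Riemann--Roch theorem and sum over $j$. The number of conditions is at most $(\rk\mathcal B_Q)\,I_Q\,m^n+O(m^{n-1})$, where
\[
I_Q=\int\Bigl[\int_{Y[r]}\exp\Bigl((2g-2)\sum_{J\in Q}|J|F_J+\sum_{J\in Q'}v_J\psi_J\Bigr)\Bigr]\prod_{J\in Q'}\frac{v_J^{|J|-2}}{(|J|-2)!}\,dv_J .
\]
The outer integral is over the simplex $v_J\geq0$, $\sum v_J/|J|\leq\lambda$. We have used that the top power of $\psi'_J$ has degree $1$.

Put $\mu=2g-2+n$. On the simplex $\sum\sqrt{v_J}\leq\sqrt{\lambda n}$ by the Cauchy--Schwarz inequality. Moreover $\prod_{J\in Q}(\mu+(2g-2)|J|)\leq2^n\mu^r$. By Lemma~\ref{psi} the inner integral is therefore at most $2^n\mu^r\exp(2\sqrt{\lambda n})$. What remains is a Dirichlet integral, and we obtain
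\[
I_Q\leq2^n\mu^r\exp(2\sqrt{\lambda n})\,\frac{\lambda^{n-r}}{(n-r)!}\prod_{J\in Q}|J|^{|J|-1}.
\]
The sum of $\prod|J|^{|J|-1}$ over the partitions with $r$ blocks is the number of forests of $r$ rooted trees on $n$ labelled vertices, which is $\binom{n-1}{r-1}n^{n-r}$. Since $n^{n-r}/(n-r)!\leq3^n$, it follows that
\[
\sum_QI_Q\leq6^n\exp(2\sqrt{\lambda n})\,(\mu+\lambda)^n .
\]
One has $\mu+\lambda\leq4\Lambda(2g-2)$ and $n\leq Rg$. By \eqref{all} and \eqref{rank}, the ratio of the total number of conditions to the dimension of the space of sections is asymptotically at most
\[
\Bigl(d^{-1/3}\,(24\Lambda)^R\exp(2R\sqrt{2\theta})\Bigr)^g .
\]
This is less than $1$, so a nonzero section satisfies all the conditions.
\end{proof}

\section{Hyperbolicity of Hurwitz spaces}\label{s4}

We identify the sections of $\mathcal K^m$ on $\Hbar$ with the $S_n$-invariant sections of $(K^m)^{\boxtimes n}$ on $W_n$.

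\begin{lem}\label{morse}
Let $s\in H^0(\Hbar,\mathcal K^m)$ vanish to order at least $2j$ along $T\subset W_n$. If $\gamma$ is an arc and $\gamma(0)$ is not degenerate, then $\ord_0\gamma^*s\geq j\ex(\gamma)$.
\end{lem}

\begin{proof}
We may assume $\gamma^*s\not\equiv0$. Choose disjoint coordinate discs $|y|<1$ centered at the points of $D$ over $t=0$. After shrinking and rescaling, $\gamma$ is defined on $\mathbb D=\{|t|<2\}$, the section $\gamma^*s$ has no zeros other than $t=0$, and $|y|<1/2$ on $D$.

The universal family gives an unramified covering of $(\mathbb D^*\times Y)\setminus D$, where $\mathbb D^*=\mathbb D\setminus\{0\}$. This space contains the product of $\mathbb D^*$ and the complement of the discs. Hence the monodromy around the fiber $t=0$ commutes with $G(\gamma(0))\supset A_d$, and is trivial. So the covering extends to an unramified covering of $(\mathbb D\times Y)\setminus D$.

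Let $h:Y\to\mathbb C$ be a smooth function which equals $y$ on each disc $|y|\leq1/2$. For small $\varepsilon$ consider the open embedding
\[
\Phi_\varepsilon:\{|t|<3/2\}\times Y\to\mathbb D\times Y,\qquad(t,y)\mapsto(t+\varepsilon h(y),y).
\]
It is holomorphic near $D_\varepsilon=\Phi_\varepsilon^{-1}(D)$. So $D_\varepsilon$ is a reduced analytic curve, finite of degree $n$ over $|t|<3/2$, and smooth outside the fiber $t=0$. Pull back the covering by $\Phi_\varepsilon$ and restrict it to the fibers. This lifts the map to $Y^{(n)}$ defined by $D_\varepsilon$ to $\mathcal H^0_{d,n}(Y)$, outside a discrete set. The lift is holomorphic because the Hurwitz space is \'etale over $Y^{(n)}$. It extends to a holomorphic map $\gamma_\varepsilon:\{|t|<3/2\}\to\Hbar$ because $\Hbar$ is finite over $Y^{(n)}$. On the circle $|t|=1$ the maps $\gamma_\varepsilon$ tend uniformly to $\gamma$. Trivialize $\mathcal K$ by means of $dy$. By Rouch\'e's theorem $\gamma_\varepsilon^*s$ has exactly $\ord_0\gamma^*s$ zeros in $|t|<1$.

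The curve $D_\varepsilon$ is parameterized by $t=u^{e_P}-\varepsilon y_P(u)$, $y=y_P(u)$. Let $\varepsilon\neq0$ be small. If $f_P\geq e_P$, then $t(u)$ has no critical point with $u\neq0$. If $f_P<e_P$, then it has $e_P-f_P$ such critical points. They are simple and tend to $0$ with $\varepsilon$. The critical values are $(1-e_P/f_P+o(1))u^{e_P}$, so they are small and nonzero. Thus, over $0<|t|<1$, the curve $D_\varepsilon$ is tangent to the fibers in exactly $\ex(\gamma)$ points, and all these tangencies are simple.

The local fundamental group of the complement of a smooth curve is cyclic. So at each tangency two branch points with equal transpositions collide. If $q$ tangencies lie over $t_0$, then a point of $W_n$ over $\gamma_\varepsilon(t_0)$ has $q$ equal pairs. By \S\ref{b2} the section $s$ is divisible there by the product of the $q$ factors $(x_a-x_b)^{2j}$. Each $(x_a-x_b)^2$ vanishes to first order in $t-t_0$. Therefore $\gamma_\varepsilon^*s$ has order at least $jq$ at $t_0$. Summing over $t_0$ proves the lemma.
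\end{proof}

\begin{pro}\label{main}
Let $d\geq\Lambda^{c_0\Lambda}$. For some $m\geq 1$ there is a nonzero $s\in H^0(\Hbar,\mathcal K^m)$ such that every arc $\gamma$ satisfies
\begin{equation}\label{key}
\ord_0\gamma^*s\ \geq\ \theta m\ex(\gamma).
\end{equation}
\end{pro}

\begin{proof}
Take $s_1$ and $s_2$ from Propositions~\ref{first} and~\ref{second}. We may assume both are sections of $(K^l)^{\boxtimes n}$ for the same $l$. The section $s_1$ has order at least $4\theta l$ along $T'$. A general point of any other component of $T$ is degenerate, so by \eqref{small} the section $s_2$ has order at least $2\lambda l\geq4\theta l$ along it.

Let $s$ be the product of the translates of $s_1s_2$ under $S_n$, and let $m=2l\cdot n!$. Then $s$ has order at least $2\theta m$ along $T$. Lemma~\ref{morse} gives \eqref{key} when $\gamma(0)$ is not degenerate.

Suppose $\gamma(0)$ is degenerate. The branch points $x_a(t)$ of a block $J$ are the roots of a Weierstrass polynomial of degree $|J|$. So $\delta_J^{|J|}=O(|t|)$ along $\gamma$. By \eqref{small} we obtain $\ord_0\gamma^*s\geq\lambda l\cdot n!=\theta mn$, and $n>\ex(\gamma)$.
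\end{proof}

\begin{block}\label{b4}
Fix $s$ as in Proposition~\ref{main}. Let $Z$ be the union of its zero set and of $\Hbar\setminus\mathcal H^0_{d,n}(Y)$. Let $\rho(y)|dy|^2$ be the metric of curvature $-1$ on $Y$, so that $\nabla^2\log\rho=2\rho$, where $\nabla^2$ is the Laplacian. It induces a metric on $\mathcal K$. We scale $s$ so that $\|s\|\leq1$.

Let $\gamma$ be a holomorphic map from a disc or from $\mathbb C$ to $\Hbar$, whose image is not contained in $Z$. Outside a discrete set the branch points are locally holomorphic functions $x_a(t)$. Put
\[
\rho_a=\rho(x_a)\,|x_a'(t)|^2,\qquad\sigma=\|\gamma^*s\|^{2/(\theta m)}.
\]
Outside a discrete set one has
\begin{equation}\label{curv}
\nabla^2\log\rho_a=2\rho_a\quad\text{if $x_a$ is not constant},\qquad
\nabla^2\log\sigma=-\frac2\theta\sum_a\rho_a .
\end{equation}
Near a point $t_0$ each of the $e_P$ functions $x_a$ belonging to a nonconstant branch $P$ satisfies $\rho_a\asymp|t-t_0|^{2(f_P/e_P-1)}$. So \eqref{key} shows that
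\begin{equation}\label{bdd}
\sigma\prod_{a\in I}\rho_a\quad\text{is locally bounded for every set of indices $I$.}
\end{equation}

We use the Ahlfors--Schwarz lemma in the following form (see \cite{De} \S3). Let $F$ be a locally bounded function on $|t|<r$. Suppose that outside a discrete set it is smooth and positive and satisfies $\nabla^2\log F\geq bF$, where $b>0$. Then $\log F$ extends to a subharmonic function, and
\begin{equation}\label{AS}
F\leq\frac{8r^2}{b\,(r^2-|t|^2)^2}.
\end{equation}
\end{block}

\begin{block}\label{b5}
Let $V$ be a resolution of an irreducible subvariety of $\Hbar$ of dimension $p\geq1$ which is not contained in $Z$. Let $V'\to V$ be the normalization of a component of $V\times_{\Hbar}W_n$ which dominates $V$. It is finite over $V$, and the branch points are morphisms $x_a:V'\to Y$. Put $K_a=x_a^*K$. Each $K_a$ is effective, and $\mathcal K=\sum K_a$ is big on $V'$. We write $K_V$ also for the pull-back of the canonical class of $V$ to $V'$. For a set $I$ of $p$ indices let $dx_I=\bigwedge_{a\in I}dx_a$.
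\end{block}

\begin{lem}\label{canon}
If $dx_I\not\equiv0$, then $K_V+\frac1\theta\mathcal K-\sum_{a\in I}K_a$ is $\mathbb Q$-effective on $V'$.
\end{lem}

\begin{proof}
The form $dx_I$ is a rational section of $K_V-\sum_{a\in I}K_a$. Let $E\subset V$ be a prime divisor. Choose coordinates $(t,z)$ at a general point of $E$, so that $E=\{t=0\}$. Each $x_a$ is a holomorphic function of $z$ and of a root of $t$. Either it is independent of $t$, or $x_a(t,z)-x_a(0,z)$ is a unit times $t^{f_P/e_P}$. Here $P$ is the corresponding branch for the arc $\gamma_z$ obtained by fixing a general $z$. Hence the coefficients of $dx_a$ in the basis $dt,dz$ have poles of order at most $\max(1-f_P/e_P,0)$ in $t$. So $dx_I$ has a pole of order at most $\ex(\gamma_z)$ in $t$. By \eqref{key} the section $s\cdot(dx_I)^{\theta m}$ is regular in codimension one on $V'$, hence regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
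Take $\theta=2$. The hypothesis of Proposition~\ref{main} holds if $c\geq4c_0$. Let $s$ and $Z$ be as in \S\ref{b4}. Apply Lemma~\ref{canon} to a resolution $V$ of $\Hbar$ and to $I=\{1,\dots,n\}$. It shows that $K_V-\frac12\mathcal K$ is $\mathbb Q$-effective on $V'$. So $\Hbar$ is of general type.

(i) Suppose $\gamma:\mathbb C\to\Hbar$ is nonconstant and its image is not contained in $Z$. Let $I$ be the set of indices of the nonconstant $x_a$, and let $n'=|I|$. One has $n'\geq1$, since $\Hbar$ is finite over $Y^{(n)}$. The function $F=(\sigma\prod_{a\in I}\rho_a)^{1/n'}$ does not depend on the local numbering of the branch points, and it is locally bounded by \eqref{bdd}. By \eqref{curv}
\[
\nabla^2\log F=\frac1{n'}\sum_{a\in I}\rho_a\ \geq\ \Bigl(\prod_{a\in I}\rho_a\Bigr)^{1/n'}\geq F.
\]
Letting $r\to\infty$ in \eqref{AS} we obtain $F=0$, a contradiction.

(ii) Let $D\subset B\times Y$ be the branch curve of $\gamma$. Let $\tilde D$ be the normalization of the union of those components of $D$ which dominate $Y$. It has degree $n'$ over $B$, with $1\leq n'\leq n$, and degree $\deg\gamma$ over $Y$. The Riemann--Hurwitz formula for the two projections gives
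\[
n'(2g(B)-2)+\sum_{P\in\tilde D}(e_P-1)=(2g-2)\deg\gamma+\sum_{P\in\tilde D}(f_P-1).
\]
Applying \eqref{key} at every point of $B$ we obtain
\[
\sum_{P\in\tilde D}(e_P-f_P)\leq\frac{\deg\gamma^*\mathcal K^m}{2m}=(g-1)\deg\gamma .
\]
Therefore $n'(2g(B)-2)\geq(g-1)\deg\gamma>0$, which implies (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Take $R=n$ and $\theta=2n$. The hypothesis of Proposition~\ref{main} holds if $c\geq6c_0$. Let $s$ and $Z$ be as in \S\ref{b4}.

(i) The expression $\omega=\|s\|^{2/(\theta m)}\sum_a\rho(x_a)|dx_a|^2$ is a Hermitian metric on the manifold $\Hbar\setminus Z$. Let $\gamma$ be a nonconstant holomorphic map from the unit disc to $\Hbar$ whose image is not contained in $Z$. Then $\gamma^*\omega=F|dt|^2$, where $F=\sigma\sum\rho_a$ is locally bounded by \eqref{bdd}. By convexity of the function $\log\sum_a\exp(v_a)$ and by \eqref{curv},
\[
\nabla^2\log F\ \geq\ \frac{2\sum\rho_a^2}{\sum\rho_a}-\frac1n\sum\rho_a\ \geq\ \frac1n\sum\rho_a\ \geq\ \frac Fn .
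\]
So by \eqref{AS} the form $\gamma^*\omega$ is at most a fixed multiple of the Poincar\'e metric. Let $w\notin Z$ and $w'\neq w$. Choose a small closed ball around $w$ which misses $Z$ and $w'$. Any chain of discs from $w$ to $w'$ contains a path which joins $w$ to the boundary of the ball inside the ball. The $\omega$-length of such a path is bounded below by a positive constant. Hence so is the Poincar\'e length of the chain.

(ii) Let $V$ be as in \S\ref{b5}. Since $V'\to Y^n$ is generically finite onto its image, the $dx_a$ span the cotangent space at a general point. So for each of the $n'\leq n$ nonconstant $x_a$ there is a set $I_a\ni a$ with $dx_{I_a}\not\equiv0$. For constant $x_a$ the bundle $K_a$ is trivial. Adding up the classes of Lemma~\ref{canon} for the sets $I_a$, we find that $n'K_V-(1-n'/\theta)\mathcal K$ is $\mathbb Q$-effective on $V'$. Since $n'/\theta\leq1/2$, the class $K_V$ is big.
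\end{proof}

\begin{proof}[Proof of Corollary~\ref{c3}]
The morphism $\mathcal H^0_{d,n}(Y)\to Pic^eY$ is dominant when $n>g$. For general $A$ no component of its fiber is contained in $Z$, so the statements involving $Z$ pass to the closures of these components. The components are of general type by the easy addition formula, since $\Hbar$ is.
\end{proof}

\appendix
\section{An estimate on the Fulton--MacPherson space}

On $Y[r]$ let $\psi_a$ be the cotangent class at the $a$-th point, and let $F_a$ be the class of a fiber of the $a$-th projection to $Y$.

\begin{lem}\label{psi}
Let $\mu\geq2g-2+r$ and let $b_a,v_a\geq0$. Then
\[
\int_{Y[r]}\exp\Bigl(\sum_ab_aF_a+\sum_av_a\psi_a\Bigr)\ \leq\ \prod_{a=1}^r(\mu+b_a)\exp(2\sqrt{v_a}).
\]
\end{lem}

\begin{proof}
Let $S\subset\{1,\dots,r\}$, and let $k=(k_a)$ be nonnegative integers with sum $|k|=r-|S|$. We claim that
\begin{equation}\label{string}
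\int_{Y[r]}\prod_a\psi_a^{k_a}\prod_{a\in S}F_a\ \leq\ \frac{\mu^{|k|}}{\prod_ak_a!}.
\end{equation}
We use induction on $r$. If $|S|=r$, both sides equal $1$. Forgetting a point $a\notin S$ exhibits $Y[r]$ as the universal curve over $Y[r-1]$, and the classes $F_i$, $i\in S$, are pull-backs. So the string and dilaton equations apply (see \cite{ACG} Ch.~XVII).

Suppose $k_a=0$ for some $a\notin S$. By the string equation the integral is the sum of the integrals over $Y[r-1]$ in which one positive exponent $k_i$ is lowered by one. By induction it is at most $\mu^{|k|-1}\sum_ik_i/\prod k_i!$, and $\sum k_i\leq\mu$. In the remaining case $k_a=1$ for all $a\notin S$, and $k_a=0$ for $a\in S$. By the dilaton equation, forgetting a point outside $S$ divides the integral by $2g-3+r\leq\mu$. This proves \eqref{string}.

Expand the exponential, using $F_a^2=0$. By \eqref{string} the integral of the lemma is at most
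\[
\sum_S\mu^{r-|S|}\prod_{a\in S}b_a\ \cdot\ \prod_a\sum_{k\geq0}\frac{v_a^k}{(k!)^2}.
\]
The first factor is $\prod(\mu+b_a)$, and $\sum_kv^k/(k!)^2\leq\exp(2\sqrt v)$.
\end{proof}

\end{document}
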